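\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\one}{\mathbf{1}}
\newcommand{\R}{\mathbb R}
\newcommand{\hr}{\mathcal H}
\newcommand{\F}{\mathcal F}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cB}{\mathcal B}
\newcommand{\cV}{\mathcal V}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\vv}{\mathbf v}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\lkl}{\langle}
\newcommand{\rkl}{\rangle}
\newtheorem{hypothesis}{Hypothesis}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
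\numberwithin{equation}{section}

\begin{document}
\title{The outgoing states of the photoelectric effect:\\
Existence and completeness of the wave operator\\ in non-relativistic QED}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct the outgoing scattering states of an ionised one-electron atom in the standard model of non-relativistic quantum electrodynamics, with Coulomb potential and without infrared cutoff, and we prove that they are complete. These states have the form predicted by Kulish and Faddeev: a dressed electron with a Dollard phase, a Bloch--Nordsieck cloud, and any number of further photons. Completeness means that every state is the sum of such a scattering state and a state whose electron has asymptotic velocity zero. It holds at fixed small $\alpha$, for all energies below a fraction of $mc^2$ that does not depend on $\alpha$. In particular the probability of ejecting an electron with non-zero velocity is exactly a sum of squared, infrared finite transition amplitudes.
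\vspace{2mm}

\noindent{\bf MSC:} 81U05, 81V10, 47A40.
\vspace{2mm}

\noindent{\bf Keywords:} Photoelectric effect, Coulomb scattering, infraparticles, asymptotic completeness.
\end{abstract}

\section{A scattering theory for the photoelectric effect}
\subsection{Introduction}
Light falls on an atom and an electron flies off. To treat this as a scattering process one needs incoming states, outgoing states, and a proof that no outgoing state is missing. In non-relativistic QED the incoming states, a ground state plus free photons, are well understood \cite{FGS1,GZ0}. The outgoing states are harder, because the escaping electron never becomes free:
\begin{itemize}
\item Bloch and Nordsieck \cite{BN} found in 1937 that a charge which changes its velocity emits infinitely many soft photons. Dollard \cite{Do} showed in 1964 that the Coulomb tail produces a divergent phase. In 1970 Kulish and Faddeev \cite{KF} proposed asymptotic states containing both effects.
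\item For an electron \emph{without potential}, scattering states with soft photon clouds were constructed by Pizzo \cite{Pi} in Nelson's model, following Fr\"ohlich \cite{Fr}, and by Chen, Fr\"ohlich and Pizzo \cite{CFP1,CFP2} in QED. For Nelson's model see also \cite{BDG,DP}. Morchio and Strocchi \cite{MS} include the Coulomb force, for classical particles without recoil.
\item Completeness for a moving electron was proved by Fr\"ohlich, Griesemer and Schlein \cite{FGS2}, with an infrared cutoff and without potential. The results \cite{DGK,FS} for massless bosons concern confined systems.
\item The photoelectric effect was studied by Bach, Klopp and Zenk \cite{BKZ}, by Zenk \cite{Z}, and by Griesemer and Zenk \cite{GZ}. These papers compute the ionisation probability to leading order in the coupling, using definitions that avoid outgoing states. In \cite{GZ} the existence of outgoing states for the ionised atom is singled out as a difficult open problem, which prevents a treatment by transition probabilities.
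\end{itemize}
We solve this problem, and we prove completeness of the resulting states as well. Section \ref{s12} contains the theorem and an outline of its proof. In Chapter \ref{ch2} we define the model and derive propagation estimates. Chapter \ref{ch3} shows that an electron without potential sheds its excess energy at a definite rate. In Chapter \ref{ch4} we construct the wave operator, determine its range and obtain the ionisation probability. Two general tools are proved in the appendix.

\subsection{Outgoing states, photon clouds and the main result}\label{s12}
We use units $\hbar=c=m=1$, put $g=\sqrt\alpha$, and consider
\[H=K+V,\qquad K=\tfrac12\big(p+gA(x)\big)^2+H_f\]
on $\hr=L^2(\R^3;\F)$. Here $V(x)\approx-\zeta/|x|$ at infinity; the main example is $V=-Z\alpha/|x|$. Precise definitions follow in Chapter \ref{ch2}.

Let $E(P)$ be the bottom of the spectrum of $K$ at total momentum $P$. For $P\in\cB:=\{|P|\le\frac15\}$ the dressed electron has velocity $v(P)=\nabla E(P)$. An electron of velocity $w$ carries the field $-d_w$, where
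\[d_w(k)=g\,\one(|k|\le1)\,\frac{P_\perp(k)w}{|k|^{1/2}\,\omega_w(k)},\qquad \omega_w(k)=|k|-k\cdot w,\qquad \omega(k)=|k|,\]
and $P_\perp(k)$ projects onto $k^\perp$. For $w\ne0$ this function is not square integrable. Formally the dressed electron is $W(-d_w)\Phi_w$, where $W(f)=e^{a^*(f)-a(f)}$ and $\Phi_w\in\F$ is the unit vector constructed in \cite{CFP2}. For an electron wave function $h$ with momenta in $\cB$, written $h\in L^2(\cB)$, and a photon wave function $f\in\fh$, we put $w=x/t$ and
\begin{align}
\Theta_t[f](x)&=W\big((e^{-it\omega}-e^{-ik\cdot x})d_w\big)\,W(e^{-it\omega}f)\,e^{-iP_f\cdot x}\Phi_w,\label{theta}\\
\cJ_t(h,f)(x)&=(e^{-itE(p)}h)(x)\,\Theta_t[f](x).\nonumber
\end{align}
The energy of these asymptotic configurations is the operator
\[H_{\rm as}=E(p)+H_{\rm rad}(v(p)),\qquad H_{\rm rad}(w)=\int\omega(k)\,\big(a(k)+d_w(k)\big)^*\big(a(k)+d_w(k)\big)\,dk\]
on $L^2(\cB)\otimes\F$.

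\begin{theorem}\label{main}
There are numbers $\lambda,\alpha_0>0$ such that the following holds for $0<\alpha\le\alpha_0$ and every $V$ satisfying Hypothesis \ref{hyp}.
\begin{enumerate}
\item[(a)] For all $h\in L^2(\cB)$ and $f\in\fh$ the limit
\[\Omega_+\big(h\otimes W(f)\Omega\big)=\lim_{t\to\infty}e^{itH}\,e^{i\zeta\,t\log t/|x|}\,\cJ_t(h,f)\]
exists. It defines an isometry $\Omega_+:L^2(\cB)\otimes\F\to\hr$ with $e^{-itH}\Omega_+=\Omega_+e^{-itH_{\rm as}}$.
\item[(b)] A vector $\psi\in\Ran\one(H<\lambda)$ is orthogonal to $\Ran\Omega_+$ if and only if
\begin{equation}\label{slow}
\lim_{t\to\infty}\|\one(|x|\ge ct)\,e^{-itH}\psi\|=0\qquad\text{for every }c>0.
\end{equation}
\end{enumerate}
\end{theorem}

The ionisation threshold $E(0)$ is $\cO(\alpha)$, and $\lambda$ does not depend on $\alpha$. So (b) covers the threshold and a range above it that is large compared with the binding energy of hydrogen. Time reversal gives the same theorem for $t\to-\infty$. We do not analyse the states with property (\ref{slow}) any further. In particular we do not prove that they all consist of a bound atom and free photons.

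The proof of (b) has four parts:
\begin{itemize}
\item The excess energy $X=K-E(P)$ of an electron without potential equals, up to a factor close to one, the energy of the photons that are leaving it plus that of the photons approaching it (Theorem \ref{obs}).
\item We remove the photons emitted so far. Since little radiation comes in, almost all of the remaining excess is radiated within a comparable time. Iteration gives a rate for the convergence of $x/t$ (Theorem \ref{relax}). Only photon energies enter here, never photon numbers.
\item This rate forces the soft photons into the coherent state in (\ref{theta}), which gives completeness for $V=0$ (Theorem \ref{free}).
\item The rate is uniform over the states that the Coulomb dynamics produces at late times. This makes the error of the Dollard approximation integrable and small (Section \ref{s43}).
\end{itemize}
Several tools are borrowed. The overall strategy is that of Enss \cite{En}, and the convexity argument in Section \ref{s43} is Graf's \cite{Gr}. We use the partition of Fock space of \cite{DG}, the radial coordinates of \cite{JP}, and a Dollard modifier in position space as in \cite{Ya}. The comparison with infrared cutoff Hamiltonians in Lemma \ref{window} follows \cite{Pi,CFFS}. The cell decomposition in Lemma \ref{cook} comes from \cite{Fr,Pi,CFP1}, and (\ref{theta}) is a position space version of the formula in \cite{BDG}.

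\section{The model, hypotheses and first estimates}\label{ch2}
\subsection{Electron, photons and their interaction}
The photon space is $\fh=\{f\in L^2(\R^3;\mathbb C^3):k\cdot f(k)=0\}$. The smooth $f\in\fh$ with compact support in $\{|k|\ne0,1\}$ form a dense subspace $\fh_0$. Let $\F$ be the Fock space over $\fh$, with vacuum $\Omega$, number operator $N$, energy $H_f=d\Gamma(\omega)$ and momentum $P_f=d\Gamma(k)$. We have $W(f)W(f')=e^{-i\im\lkl f,f'\rkl}W(f+f')$. As in \cite{CFP2}, the electron has no spin and the ultraviolet cutoff is at its rest energy:
\[A(x)=a(G_x)+a^*(G_x),\qquad G_x(k)=\one(|k|\le1)\,|k|^{-1/2}e^{-ik\cdot x}P_\perp(k).\]
The velocity operator is $\vv=p+gA(x)$.

\begin{hypothesis}\label{hyp}
$V\in L^2_{\rm loc}(\R^3)$ is real, $V(x)=-\zeta/|x|+\cO(|x|^{-1-\mu})$ as $|x|\to\infty$ for some $\zeta\in\R$ and $\mu>0$, and $-\frac14\Delta+V\ge-\lambda$.
\end{hypothesis}

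For $V=-Z\alpha/|x|$ this means $(Z\alpha)^2\le\lambda$. Throughout, $L$ stands for $H$ or $K$. For small $g$ both are self-adjoint on $D(p^2+H_f)$. The diamagnetic inequality gives
\begin{equation}\label{dia}
\tfrac14\vv^2+H_f\le L+\lambda .
\end{equation}
We also use the standard fact that $H_f^n\chi(L)$ is bounded for all $n$ and $\chi\in C_0^\infty(\R)$, see \cite{FGS1,Ma}.

The number $\lambda$ is a small absolute constant, and $g$ is small depending on $\lambda$. Constants in front of $\sqrt\lambda$ are absolute, and constants in front of a power of $g$ do not depend on $g$. All statements extend to $\hr\otimes\cG$, where $\cG$ is an auxiliary Hilbert space on which our operators act trivially.

\subsection{Properties of the dressed electron}
$K$ commutes with $P=p+P_f$. In the \emph{comoving frame}, that is, after applying $e^{iP_f\cdot x}$, the operator $P$ becomes $p$ and $K$ has the fibres $K(P)=\frac12(P-P_f+gA(0))^2+H_f$. Define $K_\sigma(P)$ by deleting the modes $|k|<\sigma$ from $A(0)$, and let $E_\sigma(P)$ be the bottom of its spectrum. We write $f^\sigma=\one(\omega\ge\sigma)f$, and $\F_\sigma$ for the Fock space of the modes $\omega\ge\sigma$. The following results are quoted.

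\begin{theorem}[{\cite{FP}; \cite[Theorem III.1]{CFP2}}]\label{shell}
Let $\alpha$ be small, $|P|,|P'|<\frac13$ and $0<\sigma\le\frac12$.
\begin{enumerate}
\item[(a)] $E$ is rotation invariant and $C^2$, with $\frac12\le\nabla^2E\le1$.
\item[(b)] $K_\sigma(P)$ has a unique normalised ground state $\Psi^\sigma(P)\in\F_\sigma$. It satisfies $\|a(k)\Psi^\sigma(P)\|\le C|k|^{-3/2}\one(\sigma\le|k|\le1)$, and $|E_\sigma-E|\le C\sigma$. With a suitable phase, the vectors $\Phi^\sigma(P)=W(d^\sigma_{\nabla E_\sigma(P)})\Psi^\sigma(P)$ have a limit $\Phi(P)$, and
\begin{align*}
\|\Phi^\sigma(P)-\Phi(P)\|+|\nabla E_\sigma(P)-\nabla E(P)|&\le C\sigma^{1/4},\\
\|\Phi^\sigma(P)-\Phi^\sigma(P')\|+|\nabla E_\sigma(P)-\nabla E_\sigma(P')|&\le C|P-P'|^{1/5}.
\end{align*}
\end{enumerate}
\end{theorem}

So $v=\nabla E$ is a bi-Lipschitz map of $\cB$ onto a ball $\cV$ of radius between $\frac1{10}$ and $\frac15$. For $w=v(P)$ we write $\Phi_w=\Phi(P)$ and $\Psi_w^\sigma=\Psi^\sigma(P)$. We extend $v$ outside $\cB$, and $d_w,\Phi_w,\Psi^\sigma_w$ outside $\cV$, as constants along rays. Since $\|(W(f)-1)\Psi\|\le2\|f\|\,\|(N+1)^{1/2}\Psi\|$, and $N$ has expectation $\cO(|\log\sigma|)$ in $\Psi_w^\sigma$, part (b) implies
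\begin{equation}\label{hoelder}
\|\Psi_w^\sigma-W(-d_w^\sigma)\Phi_w\|\le C\sigma^{1/5},\qquad
\|\Psi^\sigma_w-\Psi^\sigma_{w'}\|\le C|\log\sigma|\,|w-w'|^{1/5}.
\end{equation}
Two further facts are elementary. By the triangle inequality $\sqrt{2E_\sigma}$ is $1$-Lipschitz on $\R^3$, for every $\sigma\ge0$. Hence
\begin{equation}\label{lip}
-\sqrt{2E_\sigma(P)}\,|k|\le E_\sigma(P-k)-E_\sigma(P)\le\sqrt{2E_\sigma(P)}\,|k|+\tfrac12k^2 .
\end{equation}
Moreover $E_\sigma(P)\le\frac12P^2+Cg^2$ and $K(P)\ge\frac14(P-P_f)^2+\frac12H_f-Cg^2$. So $E(P)\le4\lambda$ implies $|P|\le\frac1{10}$.

\subsection{Propagation of the electron and of the field energy}
Choose $\chi_m\in C_0^\infty((-2\lambda,m\lambda);[0,1])$ with $\chi_m=1$ near $[-\lambda,(m-1)\lambda]$, and put $\bar\chi=\chi_6(L)$. Vectors in $\Ran\one(L\le4\lambda)$ are said to have \emph{low energy}. Let $c_0=10^{-6}$. The following maximal velocity bound is proved in the appendix.

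\begin{lemma}\label{speed}
Let $\chi\in C_0^\infty((-\infty,6\lambda))$, let $\theta$ be a unit vector, and let $I,I'\subset\R$ be half-lines at distance $R\ge c_0|t|$. Then
\[\|\one(\theta\cdot x\in I)\,e^{-itL}\chi(L)\,\one(\theta\cdot x\in I')\|\le C_n\lkl R\rkl^{-n}\quad\text{for all }n.\]
Consequently the same bound holds for $\one(|x|\ge2R+2R')e^{-itL}\chi(L)\one(|x|\le R')$.
\end{lemma}

We write $\psi_t=e^{-itL}\psi$. A low energy solution is \emph{localised} on a time interval if $\|\one(|x|\ge t/500)\psi_t\|=\cO(t^{-\infty})$ there. Lemma \ref{speed}, applied to $(L+1)\chi_5(L)$ at time zero, then gives $(L+1)F(x/t)\psi_t=\cO(t^{-\infty})$ for a smooth $F$ equal to $1$ on $|w|\ge\frac1{100}$. So $\psi_t$, $\vv\psi_t$ and $H_f\psi_t$ are negligible in $|x|\ge t/100$.

The map $f\mapsto rf(r\theta)$ identifies $\fh$ with $L^2(\R_+,dr;\mathfrak k)$, where $\mathfrak k$ is the space of square integrable tangent vector fields on $S^2$. We embed $\fh$ in $L^2(\R,dr;\mathfrak k)$ and extend $\omega$ by $r$ and $k$ by $r\theta$. On $L^2(\R;\mathfrak k)\otimes\hr$ we define
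\[s=i\partial_r,\qquad q=s-\theta\cdot x,\qquad \hat L=r+L .\]
Thus $s$ is the position of a photon along its direction of motion, and $q$ is the same position measured from the electron. Since $e^{-itr}$ translates $s$ by $t$, Lemma \ref{speed} at fixed $s$ and $\theta$ gives, for half-lines $I,I'$,
\begin{equation}\label{qspeed}
\|\one(q\in I)\,e^{-it\hat L}\bar\chi\,\one(q\in I')\|\le C_n\lkl R\rkl^{-n}\quad\text{if }R=\operatorname{dist}(I,I'+t)\ge c_0|t| .
\end{equation}
By Fourier transformation, for $\vartheta\in C_0^\infty(\R)$ and $0<\eps\le1$,
\begin{equation}\label{qlocal}
\|\one(q\in I)\,\vartheta(\hat L/\eps)\bar\chi\,\one(q\in I')\|\le C_n\big(\eps\operatorname{dist}(I,I')\big)^{-n}.
\end{equation}

Fix a smooth $\eta:\R\to[0,1]$ with $\eta=1$ on $(-\infty,\frac12]$ and $\eta=0$ on $[1,\infty)$. We regard $a\psi=(k\mapsto a(k)\psi)$ as a function with values in $\hr$, and put
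\[u_\sigma=\eta(\omega/\sigma)\,\omega^{1/2}a,\qquad u=u_1 .\]
These operators map $D(H_f^{1/2})$ into $\fh\otimes\hr$, and $u_\sigma^*u_\sigma=d\Gamma(\eta(\omega/\sigma)^2\omega)$. One should think of $\|\one(q\in I)u\psi\|^2$ as the field energy in the region $q\in I$.

\begin{lemma}\label{photon}
On low energy vectors the weak limits $u_\pm$ of $e^{it\hat L}\bar\chi ue^{-itL}$ as $t\to\pm\infty$ exist. Let $\sigma\le\frac12$ or $\sigma=1$, and let $\psi$ be a unit vector of low energy.
\begin{enumerate}
\item[(a)] $e^{it\hat L}u_\pm=u_\pm e^{itL}$. In particular $u_\pm\psi$ is supported in $0\le r\le5\lambda$.
\item[(b)] For $t\ge0$ and $R\ge-t/2$,
\[\big\|\one(\pm q\ge R)\big(\eta(\omega/\sigma)u_\pm\psi-e^{\pm it\hat L}\bar\chi u_\sigma\psi_{\pm t}\big)\big\|\le Cg\min\{\sigma^{1/2},(R+t)^{-1/2}\}.\]
\item[(c)] For $\chi\in C_0^\infty(\R)$ the operator $Q=u_\sigma\chi(L)-\chi(\hat L)u_\sigma$ obeys $\|Q(L+1)^{-1}\|\le Cg\sigma^{3/2}$ and $\|qQ(L+1)^{-1}\|\le C$. Moreover $\|(1-\bar\chi)u_\sigma\psi\|\le Cg\sigma^{3/2}$ and $\|q(1-\bar\chi)u_\sigma\psi\|\le C$.
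\item[(d)] If $\psi_t$ is localised on $[T_0,\infty)$, then $U(t)=e^{it\hat L}u\psi_t$ satisfies
\[\|\one(s\ge-0.98\,t)(U(t)-u_+\psi)\|\le Ct^{-1/2},\qquad t\ge T_0 .\]
\end{enumerate}
\end{lemma}
\begin{proof}
The pull-through formula reads
\begin{equation}\label{pull}
a(k)L=(L+\omega(k))a(k)+gG_x(k)\vv .
\end{equation}
So $u_\sigma L=\hat Lu_\sigma+S_\sigma$. As a function of $(s,\theta,x)$ we have $S_\sigma\phi=g\,n_\sigma(q)P_\perp(\theta)\vv\phi$, where $n_\sigma$ is the Fourier transform of $\max(r,0)\eta(r/\sigma)$. As $|n_\sigma(q)|\le C\sigma^2\lkl\sigma q\rkl^{-2}$,
\begin{equation}\label{source}
\|\one(|q|\ge R)S_\sigma\phi\|\le Cg\sigma^{3/2}\lkl\sigma R\rkl^{-3/2}\|\vv\phi\| .
\end{equation}
The derivative of $e^{it\hat L}\bar\chi u_\sigma\psi_t$ is $-ie^{it\hat L}\bar\chi S_\sigma\psi_t$. Split $S_\sigma\psi_t$ at $q=(R+t)/2$, and use (\ref{source}) for the upper part and (\ref{qspeed}) for the lower part. This shows that the derivative has norm at most $Cg\sigma^{3/2}\lkl\sigma(R+t)\rkl^{-3/2}$ on $q\ge R$. Hence there is norm convergence on every half-line $q\ge R$. By boundedness the weak limit exists, and integration gives (b). Negative times are treated in the same way. Part (a) follows from the existence of the limits and $L\ge-\lambda$.

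For (c), write $\chi(L)$ as a Fourier integral and use
\[u_\sigma e^{-itL}-e^{-it\hat L}u_\sigma=-i\int_0^te^{-i(t-t')\hat L}S_\sigma e^{-it'L}\,dt' .\]
Since $i[\hat L,q]=1-\theta\cdot\vv$, we have $\|qe^{-it\hat L}\Xi\|\le\|q\Xi\|+C|t|\,\|(L+1)^{1/2}\Xi\|$. The operators $qS_\sigma$ and $(L+1)^{1/2}S_\sigma$ are $L$-bounded, so the bounds on $Q$ follow. For $\chi=\chi_5$ we have $(1-\bar\chi)u_\sigma\psi=(1-\bar\chi)Q\psi$, because $(1-\bar\chi)\chi_5(\hat L)=0$ on $r\ge0$.

For (d), let $t'\ge t$. The norm of $U'(t')$ on $s\ge-0.98\,t$ is at most $\|\one(s\ge t'/50)S_1\psi_{t'}\|$. This is $\cO(t'^{-3/2})$ by localisation and (\ref{source}). So $U(t)$ converges on each half-line $s\ge-R$ at the stated rate. On such a half-line $(1-\bar\chi)U(t)\to0$ by (c) and localisation. Hence the limit is $u_+\psi$.
\end{proof}

\subsection{A class of initial states}
A vector is \emph{regular} if it equals $\chi(L)\psi^0$, where $\chi\in C_0^\infty((-\infty,3\lambda))$ and $\psi^0$ is a finite sum of product vectors, built from functions in $C_0^\infty(\R^3_x)$ and finitely many photons in $\fh_0$. For $m\le3$, the regular vectors in $\Ran\one(L<m\lambda)$ are dense in that space.

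A solution $\psi_t$ with $\|\psi\|\le1$ and energy at most $3\lambda$ is \emph{admissible from $T_0\ge1$ on} if, for all $t\ge T_0$,
\begin{align}
\|\one(|x|\ge R)\psi_t\|&\le M_nR^{-n}&&(R\ge10^{-4}t,\ n\ge1),\tag{A1}\\
\|\one(q\le-R)u\psi_t\|&\le M_0R^{-1/2}&&(R\ge1),\tag{A2}\\
\|\one(\omega\le\sigma)a\psi_t\|&\le M_0\,\sigma t&&(0<\sigma\le1).\tag{A3}
\end{align}
Condition (A2) says that little radiation is coming in. We write $C_M$ for constants that may depend on $M_0,M_1,\dots$

\begin{lemma}\label{adm}
Let $\psi$ be regular with $\|\psi\|\le1$. Then $\psi_t$ is admissible from $1$ on. If $L=H$ and $F\in C_0^\infty(\R^3;[0,1])$, then $e^{-i(t-T)K}\chi_3(K)F(x/T)\psi_T$ is admissible from $T$ on, with constants independent of $T$.
\end{lemma}
\begin{proof}
Lemma \ref{speed} gives (A1) for $\psi_t$, even for $R\ge10^{-5}t$. Applying it once more, with both radii equal to $R/4$, gives (A1) for the second solution.

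The bounds (A2) and (A3) hold for $\psi^0$, and they survive multiplication by $F(x/T)$. By (\ref{pull}),
\[\|\one(\omega\le\sigma)ae^{-itL}\phi\|\le\|\one(\omega\le\sigma)a\phi\|+C\sigma|t|\,\|(L+1)\phi\| .\]
So (A3) survives time evolution and the application of $\chi(L)$. The bound (A2) survives $\chi(L)$ by Lemma \ref{photon}(c) and (\ref{qlocal}). Finally let $\phi$ have low energy and $t\ge0$. Parts (b) and (c) of Lemma \ref{photon}, applied to $\phi_t$, show that $u\phi_t=e^{-it\hat L}\bar\chi u\phi+\cO(R^{-1/2})$ on $q\le-R$. By (\ref{qspeed}) the first term is bounded there by $\|\one(q\le-R/2)u\phi\|+\cO(R^{-\infty})$. So (A2) survives forward evolution.
\end{proof}

\section{Relaxation of an electron without potential}\label{ch3}
The subject of this chapter is the excess energy $X=K-E(P)\ge0$. From now on $\delta=10^{-3}$.

\subsection{The excess energy is carried by travelling photons}
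In a fibre $P$ let $X_\sigma=K_\sigma(P)-E_\sigma(P)$ and $\Pi_\eps=\one(X\le\eps)$. Let $H_s,P_s,A_s$ be the contributions of the modes $|k|<\sigma$ to $H_f,P_f,A(0)$.

\begin{lemma}\label{window}
Let $E(P)\le4\lambda$ and $0<\sigma\le\frac15$.
\begin{enumerate}
\item[(a)] $X_\sigma\ge\frac12H_s$ and $\pm(X-X_\sigma)\le Cg(X_\sigma+\sigma)$.
\item[(b)] On $\Ran\one(X_\sigma<\sigma/4)$ the modes $|k|\ge\sigma$ are in the state $\Psi^\sigma(P-P_s)$, and $|X_\sigma-H_s|\le C\sqrt\lambda\,H_s$.
\item[(c)] If $\sigma=16\eps$, then $\|\Pi_\eps(u_\sigma^*u_\sigma-X)\Pi_\eps\|\le(C\sqrt\lambda+o(1))\,\eps$ as $g\to0$, uniformly in $P$ and $\eps$.
\end{enumerate}
\end{lemma}
\begin{proof}
At first let $P\in\cB$ and $\sigma\le1$ be arbitrary. For fixed momenta of the soft photons, $K_\sigma(P)$ acts on $\F_\sigma$ as $K_\sigma(P-P_s)+H_s$. So (\ref{lip}) gives $X_\sigma\ge\frac12H_s$. We have $K-K_\sigma=g\vv_\sigma\cdot A_s+\frac12g^2A_s^2$, where $\vv_\sigma=\nabla_PK_\sigma$ satisfies $\vv_\sigma^2\le2(X_\sigma+1)$. The usual bounds on annihilation operators give
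\[|\lkl\phi,\vv_\sigma\cdot A_s\phi\rkl|\le C\sigma^{1/2}\|\vv_\sigma\phi\|\,\|H_s^{1/2}\phi\|,\qquad A_s^2\le C\sigma(H_s+\sigma).\]
Hence $\pm(K-K_\sigma)\le Cg(X_\sigma+\sigma)$. This implies $|E-E_\sigma|\le Cg\sigma$ and (a).

Next we check that $K_\sigma(P)$ on $\F_\sigma$ has a gap of at least $\sigma/4$ above its simple ground state. For $\sigma=1$ this is clear. Assume it for $\sigma$, and let $\sigma/4\le\sigma'\le\sigma/2$. On $\F_{\sigma'}$ the operator $X_\sigma$ has a gap of at least $\sigma'/2$. The form bound above also holds for $K_{\sigma'}-K_\sigma$. By the min-max principle $K_{\sigma'}$ has a gap of at least $\sigma'/2-Cg\sigma\ge\sigma'/4$. By induction the claim holds for all $\sigma\le\frac12$.

Now let $P$ and $\sigma$ be as in the lemma. If $X_\sigma<\sigma/4$, then $|P_s|\le\sigma/2$ and $P-P_s\in\cB$. The gap forces the hard modes into their ground state. Then $X_\sigma=E_\sigma(P-P_s)-E_\sigma(P)+H_s$, and (\ref{lip}) gives (b).

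For (c), take $F\in C_0((-1,2);[0,1])$ with $F=1$ on $[0,1]$. By (a),
\[\big\|(X_\sigma/\eps+1)^{1/2}\big[(X/\eps+1)^{-1}-(X_\sigma/\eps+1)^{-1}\big]\big\|\le Cg .\]
Approximating $(y+1)F(y)$ uniformly on $y\ge0$ by polynomials in $(y+1)^{-1}$, we get
\[\|(X_\sigma/\eps+1)^{1/2}[F(X/\eps)-F(X_\sigma/\eps)]\|=o(1).\]
The form $u_\sigma^*u_\sigma-X$ is bounded by $C(X_\sigma+\eps)$. So up to an error $o(1)\eps$ it suffices to bound $u_\sigma^*u_\sigma-X_\sigma$ on $\Ran\one(X_\sigma\le2\eps)$. There $H_s\le4\eps<\sigma/2$, so $u_\sigma^*u_\sigma=H_s$, and (b) applies.
\end{proof}

\begin{theorem}\label{obs}
Let $\gamma>0$. If $\lambda$, and then $g$, are small enough, the following holds for $L=K$. For all $\phi$ of low energy with $\|\phi\|\le1$ and all $R\ge1$,
\begin{align}
\|u_+\phi\|&\le(1+\gamma)\|X^{1/2}\phi\|,\label{O2}\\
(1-\gamma)\|X^{1/2}\phi\|&\le\|\one(q\ge\tfrac R2)u\phi_{2R}\|+\|\one(q\le-\tfrac R2)u\phi_{-2R}\|+CR^{-1/2+\delta}.\label{O1}
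\end{align}
\end{theorem}
\begin{proof}
Put $\hat P=P+k$ and $\hat X=\hat K-E(\hat P)$. The operators $u_\pm$ intertwine $(K,P)$ with $(\hat K,\hat P)$, and hence $X$ with $\hat X$. On their ranges $\hat X\ge\omega/2$, by $K\ge E(P)$ and (\ref{lip}). Since $q$ commutes with $\hat P$, the bounds (\ref{qspeed}) and (\ref{qlocal}) also hold with $\hat X$ in place of $\hat K$.

Take $\vartheta\in C_0^\infty((\frac14,1))$ with $\sum_\eps\vartheta(y/\eps)^2=1$ for $y>0$, where $\eps$ runs over the powers of $2$. Put $\phi^\eps=\vartheta(X/\eps)\phi$ and $m_\eps=\|X^{1/2}\phi^\eps\|$. Only $\eps\le16\lambda$ occurs. We have $\sum m_\eps^2=\|X^{1/2}\phi\|^2$ and $\eps\|\phi^\eps\|^2\le4m_\eps^2$. By Lemma \ref{window}(c) we may assume that, for all $t$,
\[(1-\tfrac\gamma2)m_\eps\le\|u_{16\eps}e^{-itK}\phi^\eps\|\le(1+\gamma)m_\eps .\]
The vector $u_\pm\phi^\eps=\vartheta(\hat X/\eps)u_\pm\phi$ is supported in $\omega\le2\eps$, where $\eta(\omega/16\eps)=1$. Taking the weak limit $t\to\infty$ gives $\|\vartheta(\hat X/\eps)u_+\phi\|\le(1+\gamma)m_\eps$. Summing the squares proves (\ref{O2}).

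Lemma \ref{photon}(b) with $t=R=0$, together with (c), gives
\[u_{16\eps}\phi^\eps=\one(q\ge0)u_+\phi^\eps+\one(q<0)u_-\phi^\eps+\cO(g\sqrt\eps\,\|\phi^\eps\|).\]
The error is at most $\frac\gamma2m_\eps$ for small $g$. For $\eps\ge R^{-1+\delta}$, (\ref{qlocal}) therefore yields
\[(1-\gamma)m_\eps\le\sum_\pm\|\vartheta(\hat X/\eps)\one(\pm q\ge-R)u_\pm\phi\|+\cO(R^{-\infty}).\]
The smaller $\eps$ contribute at most $R^{-1+\delta}$ to $\sum m_\eps^2$. Taking $\ell^2$ norms,
\[(1-\gamma)\|X^{1/2}\phi\|\le\sum_\pm\|\one(\pm q\ge-R)u_\pm\phi\|+CR^{-1/2+\delta}.\]
By Lemma \ref{photon}(b) we may replace $u_\pm\phi$ by $e^{\pm2iR\hat K}\bar\chi u\phi_{\pm2R}$. Then (\ref{qspeed}) gives (\ref{O1}).
\end{proof}

The excess energy also controls the mean velocity $\bar\vv_\tau=\frac1\tau\int_0^\tau e^{itK}\vv e^{-itK}dt$.

\begin{lemma}\label{vel}
If $\phi$ has low energy for $K$ and $\|\phi\|\le1$, then
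\[\|(\bar\vv_\tau-v(P))\phi\|\le C\big(\|X^{1/2}\phi\|^{1/2}+\tau^{-1/3}\big).\]
\end{lemma}
\begin{proof}
Put $\eps=\|X^{1/2}\phi\|+\tau^{-2/3}$. We may assume $\eps\le1$. For $|P|,|z|\le\frac1{10}$, convexity of $E$ gives $K(P+z)\ge E(P)+z\cdot v(P)$. This means $-z\cdot(\vv-v(P))\le X+z^2/2$. With $|z|=\sqrt\eps/10$ we get $\|\Pi_{2\eps}(\bar\vv_\tau-v(P))\Pi_{2\eps}\|\le C\sqrt\eps$. Next, $\|[X,\bar\vv_\tau]\Pi_\eps\|\le C/\tau$, so
\[(1-\Pi_{2\eps})\bar\vv_\tau\Pi_\eps=\int_0^\infty e^{-yX}(1-\Pi_{2\eps})[X,\bar\vv_\tau]\Pi_\eps e^{yX}dy\]
has norm at most $C/(\tau\eps)\le C\sqrt\eps$. Finally $\|(1-\Pi_\eps)\phi\|\le\eps^{-1/2}\|X^{1/2}\phi\|\le\sqrt\eps$.
\end{proof}

\subsection{Removing the emitted photons}\label{s32}
In this section $L$ may be $H$ or $K$. Let $T$ be large and $\sigma=T^{-1+\delta}$. Take a smooth $J:\R\to[0,1]$ with $J=0$ on $(-\infty,-\frac13]$ and $J=1$ on $[-\frac14,\infty)$. On $\fh$ define
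\[\beta=\eta(2r)\big(1-\eta(r/2\sigma)\big),\qquad b=\beta J(s/T)\beta,\qquad j_0=\cos\tfrac\pi2b,\qquad j_\infty=\sin\tfrac\pi2b .\]
Roughly, $b$ selects the photons of frequency above $\sigma$ that are emitted before time $T/4$. A subscript $t$ denotes free evolution, for example $b_t=e^{-it\omega}be^{it\omega}$. Let
\[\Gamma_t:\F\to\F(\fh\oplus\fh)=\F\otimes\F\]
be the second quantisation of the isometry $f\mapsto j_{0,t}f\oplus j_{\infty,t}f$. The second factor $\F$ is an auxiliary space: $X$, $P$, $u$ and so on refer to the first factor. Put $L^e=L\otimes1+1\otimes H_f$.

We have $a\Gamma_t=j_{0,t}\Gamma_ta$, and therefore $u\Gamma_t=\tilde\jmath_t\Gamma_tu$. Here $\tilde\jmath=\cos\frac\pi2\tilde b$ and $\tilde b=(r^{1/2}\beta)J(s/T)(r^{-1/2}\beta)$. Commuting $r^{1/2}\beta$ with $J$ gives $\|\tilde b\|\le1+C(\sigma T)^{-1}\le2$. The factors $r^{\pm1/2}\beta$ are convolutions in $s$, whose kernels have $L^1$ norm $\cO(T^{-\infty})$ on $|s|\ge T/100$. So for $R\ge T/2$,
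\begin{equation}\label{P1}
\|\one(s\le-R)(\tilde\jmath-1)\|+\|(\tilde\jmath-1)\one(s\le-R)\|=\cO(T^{-\infty}).
\end{equation}
For the same reason $(\tilde b-\beta^2)\one(s\ge-T/8)=\cO(T^{-\infty})$. The function $\cos(\frac\pi2z)/(1-z)$ is entire. Hence, if $U$ is supported in $0\le r\le\frac14$,
\begin{equation}\label{P2}
\|\tilde\jmath U\|\le C_0\big(\|\one(s\le-T/8)U\|+\|\eta(|r|/4\sigma)U\|\big)+\cO(T^{-\infty})\|U\|
\end{equation}
with an absolute constant $C_0\ge1$. We fix $\gamma$ in Theorem \ref{obs} by $6C_0\sqrt\gamma=\frac1{10}$.

\begin{lemma}\label{remove}
\begin{enumerate}
\item[(a)] If $\psi_t$ is localised on an interval in $[T/2,\infty)$, then $e^{itL^e}\Gamma_t\psi_t$ varies by $\cO(T^{-\infty})$ on this interval.
\item[(b)] Let $\psi_t$ be admissible from $T/2$ on, with energy at most $(m-1)\lambda$, where $m\le4$. Define the \emph{reduced solution}
\[\phi_t=e^{-i(t-T)L^e}\chi_m(L)\Gamma_T\psi_T,\qquad\phi=\phi_0 .\]
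Then $\phi_t-\Gamma_t\psi_t$ and $u\phi_t-\tilde\jmath_t\Gamma_tu\psi_t$ are $\cO(T^{-\infty})$, uniformly in $t\ge T/2$. Moreover
\begin{equation}\label{uplus}
\|u_+\phi\|=\|\tilde\jmath\,u_+\psi\|+\cO(T^{-\infty}).
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
(a) We have $\Gamma_t\vv=(\vv+B)\Gamma_t$, where $B$ is the field operator with form factor $g(j_{0,t}-1)G_x\oplus gj_{\infty,t}G_x$. Since $\sum_i[\vv_i,B_i]=0$,
\[\frac d{dt}e^{itL^e}\Gamma_t\psi_t=ie^{itL^e}\big(\tfrac12B^2\Gamma_t-B\cdot\Gamma_t\vv\big)\psi_t .\]
The form factor is supported in $\omega\ge\sigma$ and has norm at most $C\|J((s-t)/T)\beta G_x\|$. On the support of this $J$ we have $s\ge t/3$, whereas $\beta G_x$ is concentrated within a distance $1/\sigma$ of $s=\theta\cdot x$. So for $|x|\le t/100$ the norm is $\cO((\sigma t)^{-\infty})$. The number $N_\sigma$ of photons with $\omega\ge\sigma$ is at most $H_f/\sigma$. The region $|x|\ge t/100$ is negligible by localisation. So the derivative is $\cO(t^{-\infty})$.

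(b) Choose $f\in C_0^\infty(\R)$ equal to $1$ near $[-\lambda,(m-1)\lambda]$, with support so close to this interval that $\chi_m(L)f(L^e)=f(L^e)$. Write $f(y)=\int\check f(\tau)e^{-i\tau y}d\tau$. By (a),
\[f(L^e)\Gamma_T\psi_T=\int\check f(\tau)\,\Gamma_{T+\tau}e^{-i\tau L}\psi_T\,d\tau+\cO(T^{-\infty}).\]
Expand $\Gamma_{T+\tau}$ by Taylor's formula up to order $n$. The constant term gives $\Gamma_T\psi_T$. The other polynomial terms vanish, because $f^{(l)}(L)\psi=0$ for $l\ge1$. From $\|\partial_t^lb_t\|\le C_lT^{-l}$ we get $\|(\partial_t^n\Gamma_t)(N_\sigma+1)^{-n}\|\le C_nT^{-n}$. So the remainder is at most $C_n(\sigma T)^{-n}\sup_t\|(H_f+1)^n\psi_t\|$. This proves $\phi_T=\Gamma_T\psi_T+\cO(T^{-\infty})$, and (a) extends the estimate to all $t\ge T/2$.

The estimate for $u\phi_t$ follows from $\|u\Xi\|^2\le\|\Xi\|\,\|H_f\Xi\|$ and $\|H_f\Gamma_t\psi_t\|\le C/\sigma$. By (A1) and Lemma \ref{speed}, $\phi_t$ is localised for $t\ge T$. Apply Lemma \ref{photon}(d) to $\phi$ and to $\psi$, and use (\ref{P1}). This gives $\|\one(s\ge-R)u_+\phi\|=\|\one(s\ge-R)\tilde\jmath u_+\psi\|+\cO(T^{-\infty})$ uniformly in $R\ge T$, and (\ref{uplus}) follows.
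\end{proof}

\subsection{A rate for the convergence of the velocity}
For a solution $\psi_t=e^{-itK}\psi$ put $y(t)=e^{itK}x\psi_t$.

\begin{theorem}\label{relax}
Let $\psi_t=e^{-itK}\psi$ be admissible from $T_0$ on, where $T_0$ is large depending on the constants $M_n$. For $T\ge2T_0$ let $\phi_t$ be the reduced solution with parameter $T$ and $m=4$. Then
\begin{align}
\|X^{1/2}\phi\|&\le CT_0/T+C_MT^{-1/2+2\delta},\label{R1}\\
\|(x/T-v(P))\phi_T\|&\le C(T_0/T)^{1/5}.\label{R2}
\end{align}
Moreover $y_+=\lim_{t\to\infty}y(t)/t$ exists, and
\begin{equation}\label{R3}
D(t):=\|y(t)/t-y_+\|+1/t\le C(T_0/t)^{1/5},\qquad t\ge T_0 .
\end{equation}
The constants $C$ do not depend on the $M_n$.
\end{theorem}
\begin{proof}
\emph{Step 1: Decay of the radiation.} Let $U_+=u_+\psi$ and $e(t)=\|\one(s\le-t)U_+\|$. So $e(t)^2$ is the energy radiated after time $t$. We write $\epsilon_T$ for any error of size $C_MT^{-1/2+2\delta}$, and put
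\[a_1=\|\one(s\ge-\tfrac65T)\tilde\jmath U_+\|,\qquad a_2=\|\one(s<-\tfrac65T)\tilde\jmath U_+\| .\]
Apply (\ref{O1}) to $\phi_T$ with $R=T/8$. At time $t=\frac34T$, the condition $q\le-T/16$ and localisation force $s-t\le-T/2$. There $\tilde\jmath_t$ may be replaced by $1$, by (\ref{P1}). So the incoming term is $\cO(T^{-1/2})$ by (A2). At time $t=\frac54T$, the condition $q\ge T/16$ forces $s-t\ge-\frac65T$. By Lemma \ref{remove}, (\ref{P1}) and Lemma \ref{photon}(d), the outgoing term is at most $a_1+\epsilon_T$. Hence
\begin{equation}\label{Xa}
(1-\gamma)\|X^{1/2}\phi\|\le a_1+\epsilon_T .
\end{equation}
Together with (\ref{uplus}) and (\ref{O2}) this gives $(a_1^2+a_2^2)^{1/2}\le(1+3\gamma)a_1+\epsilon_T$. Therefore
\[a_2\le3\sqrt\gamma\,a_1+\epsilon_T .\]
By (\ref{P1}), $a_2=e(\frac65T)+\cO(T^{-\infty})$. To bound $a_1$ we use (\ref{P2}). The operator $\eta(|r|/4\sigma)$ is a convolution in $s$ on the scale $1/\sigma\ll T$. Treating the regions $s<-T/4$ and $s\ge-T/4$ separately, and using Lemma \ref{photon}(d) in the second, we find
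\[\|\eta(|r|/4\sigma)U_+\|\le e(T/8)+\|\eta(|r|/4\sigma)u\psi_T\|+\epsilon_T .\]
By (A3) the middle term is at most $C_M\sigma^{3/2}T$, which is again an error $\epsilon_T$. So $a_1\le2C_0e(T/8)+\epsilon_T$, and by the choice of $\gamma$,
\[e(\tfrac65T)\le\tfrac1{10}\,e(\tfrac18T)+\epsilon_T .\]
The ratio of the two times is $9.6<10$, and $e\le C$. Iteration gives $e(T)\le CT_0/T+\epsilon_T$. Now (\ref{Xa}) implies (\ref{R1}).

\emph{Step 2: The trajectory is almost straight.} Let $T\le t\le4T$. We have $x\psi_t=\chi_4(K)x\psi_t+\cO(1)$. By (A1) and Lemma \ref{speed}, the solution that equals $T^{-1}\chi_4(K)x\psi_t$ at time $t$ is localised on $[T,t]$. Lemma \ref{remove} therefore gives
\[\Gamma_Te^{-iTK}y(t)=e^{i(t-T)K^e}x\phi_t+\cO(1)=x\phi_T+(t-T)\bar\vv_{t-T}\phi_T+\cO(1).\]
(To replace $x\Gamma_t\psi_t$ by $x\phi_t$, interpolate with the bound $\cO(T^2)$ for $x^2$ on both vectors.) By Lemma \ref{vel} and (\ref{R1}), for large $T_0$,
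\begin{equation}\label{straight}
\big\|\Gamma_Te^{-iTK}\big(y(t)-y(T)\big)-(t-T)v(P)\phi_T\big\|\le CT(T_0/T)^{1/5}.
\end{equation}
So on $[T,4T]$ the function $y$ is affine up to this error, with slope $z_T=e^{iTK}\Gamma_T^*v(P)\phi_T$. Comparison on $[2T,4T]$ gives $\|z_{2T}-z_T\|\le C(T_0/T)^{1/5}$. Sum over $T=2^nT_0$, $n\ge1$, and use $\|y(t)\|\le Ct$ for $T_0\le t\le2T_0$. This proves (\ref{R3}). Finally (\ref{R3}) gives $\|y(2T)-2y(T)\|\le CT(T_0/T)^{1/5}$. With (\ref{straight}) for $t=2T$ this proves (\ref{R2}).
\end{proof}

The vector $(\vv-x/t)\psi_t$ does not become small, because $\vv$ contains the vacuum fluctuations of $A$. The next lemma shows that its time integrals do.

\begin{lemma}\label{parts}
Let $\psi_t$ be as in Theorem \ref{relax}, and $T_0\le S\le S'\le2S$. Let $F(t,w)$ be smooth and supported in $|w|\le1$, with all derivatives in $t\partial_t$ and $\partial_w$ up to second order bounded by $1$. If $L=H$, assume also that $F$ vanishes on a fixed ball around $w=0$ and that $S$ is large. Then
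\[\Big\|\int_S^{S'}e^{itL}F(t,x/t)\,(\vv-x/t)\psi_t\,\frac{dt}t\Big\|\le C\sup_{S\le t\le S'}D(t).\]
\end{lemma}
\begin{proof}
Put $B_t=e^{itL}F(t,x/t)e^{-itK}$ and $z(t)=y(t)/t-y_+$. The integral equals $\int B_tz'(t)\,dt$. We have $\|B_t'(K+1)^{-1/2}\|\le C/t$, where for $L=H$ we use $V=\cO(1/t)$ on the support of $F$. The vector $(1-\chi_4(K))y(t)=e^{itK}[x,\chi_4(K)]\psi_t$ is bounded in $D(K)$. Hence $\chi_4(K)y_+=y_+$ and $\|(K+1)^{1/2}z(t)\|\le CD(t)$. Now integrate by parts.
\end{proof}

\section{The wave operator and the ionisation probability}\label{ch4}
\subsection{Existence of outgoing scattering states}
From now on the function $f$ in (\ref{theta}) may depend continuously on $w\in\cV$; it is extended along rays like $d_w$. Suppose that $f_w$ vanishes for $\omega<\sigma$, and put $\xi_w=d_w+f_w$. With $w=x/t$, define
\[\tilde\Theta_t^\sigma(x)=W(e^{-it\omega}\xi^\sigma_w)\,e^{-iP_f\cdot x}\Psi_w^\sigma .\]
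By (\ref{hoelder}) and the Weyl relations, $\tilde\Theta_t^\sigma(x)$ converges as $\sigma\to0$ to
\begin{equation}\label{phase}
\tilde\Theta_t=e^{i\Upsilon_t}\Theta_t[f],\qquad \Upsilon_t=\im\lkl d_w,f_w\rkl+\im\lkl e^{-it\omega}(2f_w+d_w),e^{-ik\cdot x}d_w\rkl .
\end{equation}
Here the imaginary part is taken under the integral. The modes below $\sigma$ contribute a coherent state whose amplitude and phase are $\cO(\sigma(t+|x|))$. Hence
\begin{equation}\label{cut}
\|\tilde\Theta_t(x)-\tilde\Theta^\sigma_t(x)\|\le C\sigma^{1/5}+C\sigma(t+|x|).
\end{equation}
As $t\to\infty$, $\Upsilon_t$ converges uniformly in $w\in\cV$. This follows from the Riemann--Lebesgue lemma and the convergence of $\int_0^\infty r^{-1}\sin r\,dr$.

Let $\kappa(r)=\cos\big(\frac\pi2(1-\eta(|r|/2))^2\big)$. This function is smooth and even. It equals $1$ for $|r|\le1$ and $0$ for $|r|\ge2$.

\begin{lemma}\label{cook}
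Fix $f^0\in\fh_0$. Let $T$ be large, $T^{-1+\delta}\le\rho\le\frac14$, and $\xi_w=\kappa(\omega/\rho)d_w+f^0$. Consider the two cases:
\begin{enumerate}
\item[(i)] $L=K$ and $h_t=e^{-itE(p)}h$, where $h\in L^2(\cB)\otimes\cG$, $\|h\|\le1$ and $\|(x/T-v(p))h_T\|\le T^{-1/6}$.
\item[(ii)] $L=H$ and $h_t=e^{-itE(p)+i\zeta\log t/|v(p)|}h$, where $h\in C_0^\infty(\{0<|p|<\frac15\})$ is fixed.
\end{enumerate}
Then $e^{itL}h_t\tilde\Theta_t$ converges as $t\to\infty$. The limit differs from $e^{iTL}h_T\tilde\Theta_T$ by at most $CT^{-\mu'}$ for some $\mu'>0$. In case (i), $C$ and $\mu'$ do not depend on $h$ and $\rho$.
\end{lemma}
\begin{proof}
In both cases $\|(x/t-v(p))h_t\|\le Ct^{-1/6}$ for $t\ge T$, because $x-tv(p)$ is conserved by $e^{-itE(p)}$. It suffices to bound the variation on each interval $[S,2S]$, $S\ge T$, by $CS^{-\mu'}$. Put $\varsigma=S^{-2}$.

Let $\mathcal C=\cV$ in case (i), and $\mathcal C=v(\supp h)$ in case (ii). Take $\cO(\ell^{-3})$ functions $\vartheta_j\ge0$, supported in balls of radius $\ell$ around points $w_j$, with $|\nabla\vartheta_j|\le C/\ell$. We require $\sum\vartheta_j\le1$, with equality on $\mathcal C$. Fix $F\in C_0^\infty(\{|w|<\frac12\})$ with $F=1$ on all these balls. In case (ii) let $F$ vanish near $0$. Define the dressed wave packets
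\[\varphi_{j,t}=e^{-iP_f\cdot x}\,\Psi^\varsigma_{v(p)}\,\vartheta_j(v(p))\,h_t .\]
By Lemma \ref{semi} and (\ref{hoelder}),
\begin{equation}\label{wkb}
\varphi_{j,t}=\vartheta_j(x/t)\,h_t(x)\,e^{-iP_f\cdot x}\Psi^\varsigma_{x/t}+\cO(\epsilon),\qquad\epsilon=\ell^{-1}S^{-1/200}\log S .
\end{equation}
Likewise $\sum_j\vartheta_j(x/t)h_t=h_t+\cO(\epsilon)$. Put $W_{j,t}=W(e^{-it\omega}\xi^\varsigma_{w_j})$. For $|w-w_j|\le\ell$, replacing the Weyl operator in $\tilde\Theta^\varsigma_t$ by $W_{j,t}$ costs $\cO(\ell\log S)$. With (\ref{cut}) we obtain
\[h_t\tilde\Theta_t=\sum_jF(x/t)W_{j,t}\varphi_{j,t}+\cO(\ell\log S+\ell^{-3}\epsilon).\]

We now apply $L-i\partial_t$ to one summand. Conjugation by $W_{j,t}$ only replaces $A(x)$ by $A(x)+A_j(t,x)$, where $A_j=2\re\lkl G_x,e^{-it\omega}\xi_{w_j}^\varsigma\rkl$ is divergence free. For $|x|\le t/2$ the contribution of $f^0$ to $A_j$ is $\cO(t^{-\infty})$. The contribution of the cloud is
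\[2g\int_{S^2}d\theta\,\frac{P_\perp(\theta)w}{1-\theta\cdot w}\int_\varsigma^\infty\kappa(r/\rho)\cos\big(r(t-\theta\cdot x)\big)\,dr\]
for some $w\in\cV$. Since $\kappa$ is smooth and even, this is $\cO(\varsigma)+\cO((\rho t)^{-\infty})=\cO(S^{-2})$. Three further errors remain.
\begin{itemize}
\item The infrared cutoff gives $\|(K-E(P))\varphi_{j,t}\|\le C\varsigma$. Indeed $\Psi^\varsigma$ has no soft photons, $\|\one(\omega<\varsigma)G_0\|\le C\varsigma$, and $|E-E_\varsigma|\le C\varsigma$.
\item The Heisenberg derivative of $F(x/t)$ is $t^{-1}(\vv-x/t)\cdot\nabla F(x/t)+\cO(t^{-2})$. By (\ref{wkb}), $\nabla F(x/t)\varphi_{j,t}=\cO(\epsilon)$. This vector is also bounded in $D(K)$. So the error is $\cO(t^{-1}\sqrt\epsilon)$.
\item In case (ii) there is the term $F(x/t)\big(V+\zeta/(t|v(P)|)\big)\varphi_{j,t}$. By (\ref{wkb}), and its analogue for $\vartheta_j(w)/|w|$, it is $\cO(\epsilon/t+t^{-1-\mu})$.
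\end{itemize}
So the variation on $[S,2S]$ is $\cO(\ell\log S+\ell^{-3}(\sqrt\epsilon+S^{-\mu}))$. Choose for $\ell$ a sufficiently small negative power of $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
We treat $H$ and $K$ together, with $\zeta=0$ for $K$. For $h\in L^2(\cB)$ and bounded continuous $F$, Lemma \ref{semi} and approximation give
\begin{equation}\label{Fv}
\big(F(x/t)-F(v(p))\big)e^{-itE(p)}h\to0,\qquad\one(x/t\notin\cV)\,e^{-itE(p)}h\to0 .
\end{equation}
For $x=tw$ with $w\in\cV$,
\[\lkl\Theta_t[f],\Theta_t[f']\rkl=\lkl W(e^{-it\omega_w}f_w)\Phi_w,W(e^{-it\omega_w}f'_w)\Phi_w\rkl\to\lkl W(f_w)\Omega,W(f'_w)\Omega\rkl .\]
The convergence is uniform in $w$, since $e^{-it\omega_w}\to0$ weakly, uniformly in $w$, and the vectors $\Phi_w,f_w,f'_w$ lie in compact sets. So the scalar products of the vectors $\cJ_t(h,f)$ converge to those of the vectors $h(p)W(f_{v(p)})\Omega$ in $L^2(\cB)\otimes\F$. It therefore suffices to prove that the limit exists for a total set of such vectors. It then exists for all of them and defines an isometry.

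Lemma \ref{cook} with $\rho=\frac14$, together with (\ref{phase}) and (\ref{Fv}), provides such a set. Here $h$ is a smooth function times the limit of $e^{i\Upsilon_t}$, and $f_w=(\kappa(4\omega)-1)d_w+f^0$ with $f^0\in\fh_0$. In case (ii), Lemma \ref{semi} allows us to replace $e^{i\zeta\log t/|v(p)|}$ by $e^{i\zeta t\log t/|x|}$.

It remains to prove the intertwining relation. Put $d'=(e^{-i\tau\omega}-1)d_w\in\fh$. Then
\[e^{-i\tau H_{\rm rad}(w)}=e^{i\im\lkl d_w,d'\rkl}\,W(d')\,e^{-i\tau H_f}.\]
In $\Theta_{t+\tau}[f]$ we may replace $x/(t+\tau)$ by $x/t$, because this changes the arguments of the Weyl operators by $o(1)$ in $\fh$. By the Weyl relations and the Riemann--Lebesgue lemma,
\[W\big((e^{-i(t+\tau)\omega}-e^{-ik\cdot x})d_w\big)=e^{i\im\lkl d_w,d'\rkl+o(1)}\,W\big((e^{-it\omega}-e^{-ik\cdot x})d_w\big)\,W(e^{-it\omega}d').\]
The Dollard phase changes by $\cO(\log t/|x|)$. So the shift $t\to t+\tau$ amounts to applying $e^{-i\tau H_{\rm as}}$.
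\end{proof}

We denote the two wave operators by $\Omega_H=\Omega_+$ and $\Omega_K$, their ranges by $\cR_L$, and the projections onto these ranges by $\Pi_L$. Then $\Pi_L$ commutes with $L$. By construction and (\ref{Fv}), for all $\Xi$ and all bounded continuous $F$,
\begin{align}
e^{itL}F(x/t)e^{-itL}\Omega_L\Xi&\to\Omega_LF(v(p))\Xi,\label{asv}\\
e^{itH}e^{i\zeta t\log t/|x|}e^{-itK}\Omega_K\Xi&\to\Omega_H\Xi .\label{chain}
\end{align}
Next we show that photons which have been removed can be put back without leaving $\cR_L$.

\begin{lemma}\label{back}
Fix the parameter $T$ of Section \ref{s32}. For all $\psi\in\hr$ and $\phi\in\hr\otimes\F$,
\[\|(\Pi_L\otimes1)\phi\|\le\|\Pi_L\psi\|+\limsup_{t\to\infty}\|e^{-itL^e}\phi-\Gamma_t\psi_t\| .\]
\end{lemma}
\begin{proof}
It suffices to show that $e^{itL}\Gamma_t^*e^{-itL^e}$ converges strongly on $\cR_L\otimes\F$, with limits in $\cR_L$. We check this on the vectors $\Omega_L(h\otimes W(f)\Omega)\otimes W(f')\Omega$ with $f\in\fh_0$. Since $\Gamma_t$ commutes with functions of $x$, we may work at fixed $x=tw$, $w\in\cV$. We write $\simeq$ for equality up to a phase that converges uniformly in $w$. If $\xi_w$ and $f_w$ vanish near $k=0$, then $W(e^{-it\omega}\xi_w)\Theta_t[f]\simeq\Theta_t[f+\xi]$.

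Put $\Theta^0_t=\Theta_t[-d^\sigma]$ and $\xi=d^\sigma+f$, so that $\Theta_t[f]\simeq W(e^{-it\omega}\xi)\Theta_t^0$. We have $\Gamma_t\Psi=\mathcal U_t(\Psi\otimes\Omega)$, where $\mathcal U_t$ is the second quantisation of the rotation
\[\begin{pmatrix}j_{0,t}&-j_{\infty,t}\\ j_{\infty,t}&j_{0,t}\end{pmatrix}.\]
This rotation is the identity on $\omega<\sigma$. Up to a unitary acting on these modes, $\Theta^0_t$ equals $e^{-iP_f\cdot x}W(-d_w^\sigma)\Phi_w$. Moreover $e^{ik\cdot x}b_te^{-ik\cdot x}=e^{-it\omega_w}be^{it\omega_w}\to0$ strongly, uniformly in $w$, because $J$ vanishes near $-\infty$. Hence $\mathcal U_t^*(\Theta_t^0\otimes\Omega)=\Theta^0_t\otimes\Omega+o(1)$. Commuting $\mathcal U_t^*$ through the Weyl operators, we obtain
\[\Gamma_t^*\big(\Theta_t[f]\otimes W(e^{-it\omega}f')\Omega\big)\simeq e^{-\frac12\|j_0f'-j_\infty\xi\|^2}\,\Theta_t[j_0\xi+j_\infty f'-d^\sigma]+o(1).\]
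By (\ref{Fv}), the right hand side leads to a vector in $\cR_L$.
\end{proof}

\subsection{Completeness without potential}
\begin{theorem}\label{free}
$\Ran\one(K<3\lambda)\subset\cR_K$.
\end{theorem}
\begin{proof}
As $\Pi_K$ commutes with $K$, it suffices to prove $\|\Pi_K\psi\|\ge\frac12$ for every regular unit vector $\psi$. Fix $T_0$ as in Theorem \ref{relax}, and let $\phi_t$ be the reduced solution with parameter $T$. We let $T\to\infty$. Recall $\sigma=T^{-1+\delta}$, and put $\sigma_1=T^{-1+5\delta}$. Let $\phi'=e^{iP_f\cdot x}\phi_T$ be the state in the comoving frame. By (A1) only $w=x/T\in\cV$ matters.

\emph{Step 1: The modes above $\sigma_1$.} Let $\Pi_1(w)$ project these modes onto $\Psi^{\sigma_1}_w$. By (\ref{R1}) and Lemma \ref{window}(a), $\lkl\phi',X_{\sigma_1}\phi'\rkl\le(Cg+o(1))\sigma_1$. So Lemma \ref{window}(b) and (\ref{hoelder}) give $\|(1-\Pi_1(v(p)))\phi'\|\le C\sqrt g+o(1)$. By (\ref{R2}) and Lemma \ref{semi},
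\begin{equation}\label{hard}
\|(1-\Pi_1(x/T))\phi'\|\le C\sqrt g+o(1),
\end{equation}
where $C$ does not depend on $\psi$.

\emph{Step 2: The modes below $\sigma_1$.} For $|k|\le2\sigma_1$ let $Y(t,x)=x\int_0^1e^{i\tau(\omega t-k\cdot x)}d\tau$. Then $(\partial_t+\frac xt\cdot\nabla)Y=\frac xte^{i(\omega t-k\cdot x)}$. So (\ref{pull}) gives
\begin{multline*}
\frac d{dt}\,e^{itK}\big[e^{it\omega}a(k)+ig\omega^{-1/2}P_\perp Y\big]\psi_t\\
=ig\omega^{-1/2}P_\perp e^{itK}\Big[\big(\nabla Y-e^{i(\omega t-k\cdot x)}\big)(\vv-x/t)-\tfrac i2\Delta Y\Big]\psi_t .
\end{multline*}
Integrate from $T_0$ to $T$. The region $|x|\ge t/2$ contributes $\cO(\omega^{-1/2})$ by (A1). On $|x|\le t$ the coefficient of $\vv-x/t$, as a function of $(t,x/t)$, is $\cO(\lkl\omega T\rkl^3)$ together with the derivatives required in Lemma \ref{parts}. The integral of $|\Delta Y|$ is $\cO(\lkl\omega T\rkl^2)$. We use Lemma \ref{parts} and (\ref{R3}) on dyadic intervals. For $x/T\in\cV$ we have
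\[-ig\omega^{-1/2}e^{-iT\omega}P_\perp Y(T,x)=(e^{-iT\omega}-e^{-ik\cdot x})d_{x/T}(k)=:c(k).\]
So, on this set of $x$,
\[\|(a(k)-c(k))\psi_T\|\le\|a(k)\psi_{T_0}\|+C_M\,\omega^{-1/2}\lkl\omega T\rkl^3T^{4/5}.\]
The square of the right hand side has integral $\cO(T^{-2/5+40\delta})=o(1)$ over $|k|\le2\sigma_1$.

Now we use $a\Gamma_T=j_{0,T}\Gamma_Ta$ and three properties of $j_0$.
\begin{itemize}
\item Its $n$-fold commutator with $\omega$ is $\cO(T^{-n})$. Hence $\one(\omega<\sigma_1)j_{0,T}\one(\omega>2\sigma_1)=\cO(T^{-\infty})$.
\item As in Lemma \ref{remove}(a), $(j_{0,T}-1)e^{-ik\cdot x}d_w=\cO(T^{-\infty})$.
\item We have $\|(b-\beta^2)\beta^{2n}d_w\|\le4T^{-1}\|s\beta^{2n+1}d_w\|\le C(n+1)T^{-\delta}$. Summing the cosine series gives $j_0d_w=\cos(\frac\pi2\beta^2)d_w+\cO(T^{-\delta})$.
\end{itemize}
On $\omega<\sigma_1$ we have $\cos(\frac\pi2\beta^2)=\kappa(\omega/\sigma)$. Define
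\[z_w=\one(\omega<\sigma_1)\big(e^{-iT\omega_w}\kappa(\omega/\sigma)-1\big)d_w .\]
We have shown that, in the comoving frame, $\int_{\omega<\sigma_1}(a-z_{x/T})^*(a-z_{x/T})\,dk$ has expectation $o(1)$ in $\one(x/T\in\cV)\Gamma_T\psi_T$. Let $\Pi_2(w)$ project the modes below $\sigma_1$ onto $W(z_w)\Omega$. It follows that
\begin{equation}\label{soft}
\|(1-\Pi_2(x/T))\phi'\|=o(1).
\end{equation}

\emph{Step 3: Overlap with a scattering state.} Let $\xi_w=\kappa(\omega/\sigma)d_w$ and $\varsigma=T^{-2}$. Let $B(w):\F\to\mathbb C$ be the scalar product with $W(e^{-iT\omega_w}\xi^\varsigma_w)\Psi_w^\varsigma$, which is $\tilde\Theta_T^\varsigma(Tw)$ in the comoving frame. By (\ref{hoelder}) and (\ref{cut}) this vector equals $W(z_w)\Psi_w^{\sigma_1}$, up to a phase and an error $o(1)$. The latter vector spans the range of $\Pi_1(w)\Pi_2(w)$. So (\ref{hard}) and (\ref{soft}) give $\|B(x/T)\phi'\|^2\ge\frac34$ for small $g$ and large $T$.

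On the support of $\xi_w$ we have $T|k|\le2T^\delta$. So $\|B(w)-B(w')\|\le CT^{2\delta}|w-w'|^{1/5}$. Extend $B$ along rays, take $\tilde B$ from Lemma \ref{semi}, and put
\[h_T=\tilde B(v(p))\phi'\in L^2(\cB)\otimes\F .\]
Then $h_T=B(x/T)\phi'+o(1)$, since $2\delta<\frac1{200}$. Hence $|\lkl h_T\tilde\Theta_T,\phi_T\rkl|\ge\frac34-o(1)$. By (\ref{R2}) and the bound on $\nabla\tilde B$, we have $\|(x/T-v(p))h_T\|\le T^{-1/6}$ for large $T$. So Lemma \ref{cook}(i) applies with $\rho=\sigma$. It shows that $h_T\tilde\Theta_T$ has distance $o(1)$ from $\cR_K\otimes\F$. Thus $\|(\Pi_K\otimes1)\phi\|\ge\frac34-o(1)$, and Lemmas \ref{back} and \ref{remove} give $\|\Pi_K\psi\|\ge\frac34$.
\end{proof}

\subsection{Completeness with the Coulomb potential}\label{s43}
\begin{proof}[Proof of Theorem \ref{main}(b)]
If (\ref{slow}) holds, then (\ref{asv}) gives $F(v(p))\Omega_+^*\psi=0$ for every $F$ vanishing near $0$. Hence $\Omega_+^*\psi=0$.

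Conversely, let $\psi\in\Ran\one(H<\lambda)$ be a unit vector orthogonal to $\cR_H$. Call $f$ a \emph{test function} if $0\le f\in C_0^\infty(\{0<|w|<1\})$ and $f$ is convex on $|w|\le\frac12$. For each $c>0$ there is a test function with $f>0$ and Hessian $f''\ge1$ on $c\le|w|\le\frac12$. By Lemma \ref{speed} it is enough to prove $\lkl\psi_t,f(x/t)\psi_t\rkl\to0$ for every test function $f$.

Fix $f$. Choose $F_1\in C_0^\infty(\{0<|w|<1\};[0,1])$ equal to $1$ on $\supp f$, and a test function $f_1$ with $f_1''\ge F_1^2$ on $|w|\le\frac12$. Let $\eps>0$. The constants $C$ below do not depend on $\eps$.

\emph{Step 1: Reduction to a state that radiates little.} Approximate $\psi$ by a regular vector of energy below $\lambda$. Form its reduced solution with $m=2$ and a large parameter $T_1$. By (\ref{uplus}) and (\ref{P2}), the norm of $u_+$ on this solution tends to $0$ as $T_1\to\infty$. Approximate once more by a regular vector, and use Lemma \ref{back}. We obtain a regular $\phi\in\hr\otimes\F$ of energy below $2\lambda$ with $\|\phi\|\le1$ and
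\begin{equation}\label{red}
\|u_+\phi\|\le\eps,\qquad\|(\Pi_H\otimes1)\phi\|\le\eps,\qquad\sup_{t\ge T_1}\|e^{-itH^e}\phi-\Gamma_t\psi_t\|\le\eps .
\end{equation}
The motion in the auxiliary factor plays no further role, so we now write $\phi_t=e^{-itH}\phi$. Put $w=x/t$, $\lkl B\rkl_t=\re\lkl\phi_t,B\phi_t\rkl$ and $\varrho(t)=\lkl f(w)\rkl_t$. By (\ref{red}) it suffices to prove $\limsup\varrho(t)\le C\eps^{1/16}$.

\emph{Step 2: Far from the nucleus the excess energy is small.} For $F\in C_0^\infty(\R^3\setminus\{0\};[0,1])$ put $\varphi^t=\chi_3(K)F(w)\phi_t$. Since $V=\cO(1/t)$ on the support of $F(w)$, we have, for fixed $\tau$,
\begin{equation}\label{far}
e^{-i\tau K}\varphi^t=F(x/t)\phi_{t+\tau}+o(1)\qquad(t\to\infty).
\end{equation}
By interpolation this also holds in $D(K^{1/2})$. Lemma \ref{photon}(b),(c) gives $\|\one(q\ge R/2)u\phi_t\|\le\eps+CR^{-1/2}$, and (A2) bounds the incoming part. Apply (\ref{O1}) to $\varphi^t$, let $t\to\infty$, and then let $R\to\infty$. We get
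\begin{equation}\label{Xsmall}
\limsup_{t\to\infty}\|X^{1/2}\varphi^t\|\le2\eps .
\end{equation}

\emph{Step 3: There are times at which the electron is outgoing.} Choose $\tilde v\in C_0^\infty(\R^3;\R^3)$ with $|\tilde v|\le1$ and $|\tilde v-v|\le\eps$ on $\cB$. Write $\tilde v=\tilde v(P)$, and put
\[\Lambda(t)=\lkl f(w)+\nabla f(w)\cdot(\tilde v-w)\rkl_t .\]
The operator $\tilde v(P)$ commutes with $K$. It is an average of translations with a rapidly decreasing weight, so Hypothesis \ref{hyp} gives $\nabla f(w)\cdot[V,\tilde v]\phi_t=o(1/t)$. Therefore
\[t\varrho'=\lkl(\vv-w)\cdot\nabla f(w)\rkl_t+o(1),\qquad t\Lambda'=\lkl(\vv-w)\cdot f''(w)(\tilde v-w)\rkl_t+o(1).\]
Average over $[t,t+\tau]$ with $\tau=\eps^{-2}$, and denote averages by a bar. Averaging changes $\varrho$ and $\Lambda$ by $o(1)$. The operators $\nabla f(w)$ and $f''(w)(\tilde v-w)$ commute with $e^{-i\tau'K}$ up to $o(1)$ on low energy vectors, for $\tau'\le\tau$. So by (\ref{far}), with $F=1$ near $\supp f$, averaging replaces $\vv\phi_t$ by $\bar\vv_\tau\varphi^t$. By (\ref{Xsmall}) and Lemma \ref{vel}, this equals $\tilde v\varphi^t+\cO(\sqrt\eps)$. Hence, for large $t$,
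\begin{equation}\label{graf}
(t\bar\varrho)'=\bar\Lambda+\cO(\sqrt\eps),\qquad t\bar\Lambda'\ge\lkl(\tilde v-w)\cdot f''(w)(\tilde v-w)\rkl_t-C\sqrt\eps .
\end{equation}
The region $|w|>\frac12$ is negligible, so $t\bar\Lambda'\ge-C\sqrt\eps$. The first relation shows that $\varrho(t)$ is the mean of $\bar\Lambda$ over $[1,t]$, up to $\cO(\sqrt\eps)$. It follows that
\[\varrho(T)\ge\varrho(t)-C\sqrt\eps\,\big(1+\log(T/t)\big)\qquad\text{for large $t$ and all }T\ge t.\]
Now integrate the second relation in (\ref{graf}), for $f_1$ instead of $f$, over $0\le\log(T/t)\le\eps^{-1/4}$. Since $\Lambda$ is bounded, for every large $t$ there is a $T\ge t$ with
\begin{equation}\label{good}
\|F_1(x/T)(\tilde v-x/T)\phi_T\|\le C\eps^{1/8},\qquad\varrho(t)\le\varrho(T)+C\eps^{1/4}.
\end{equation}

\emph{Step 4: From such a time on, the Dollard approximation holds.} Put
\[\varphi_t=e^{-i(t-T)K}\chi_3(K)F_1(x/T)\phi_T .\]
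By Lemma \ref{adm} this solution is admissible from $T$ on, with constants independent of $T$. So for large $T$, Theorem \ref{relax} gives $D(t)\le C(T/t)^{1/5}$, with $C$ independent of $\eps$. On the other hand $e^{-iTK}y(t)=x\varphi_T+(t-T)\bar\vv_{t-T}\varphi_T$. By (\ref{good}), (\ref{Xsmall}) and Lemma \ref{vel}, this equals $tv(P)\varphi_T+\cO(\eps^{1/8}t)$ for all $t\ge T$. Hence
\begin{equation}\label{Dsmall}
D(t)\le C\min\{\eps^{1/8},(T/t)^{1/5}\}\le C\eps^{1/16}(T/t)^{1/10}.
\end{equation}
Let $f_t(w)=f(w)e^{i\zeta\log(t/T)/|w|}$. Then
\[\frac d{dt}e^{itH}f_t(w)\varphi_t=e^{itH}\Big[\frac1t\nabla f_t\cdot(\vv-w)-\frac i{2t^2}\Delta f_t+i\Big(V+\frac\zeta{|x|}\Big)f_t\Big]\varphi_t .\]
The last two terms have integral $o(1)$ over $[T,\infty)$ as $T\to\infty$. By Lemma \ref{parts} and (\ref{Dsmall}), the first term has integral at most $C(n+1)^32^{-n/10}\eps^{1/16}$ over $[2^nT,2^{n+1}T]$. By Theorem \ref{free}, $\varphi_T\in\cR_K\otimes\F$. So (\ref{asv}) and (\ref{chain}) show that $e^{itH}f_t(w)\varphi_t$ converges to a vector in $\cR_H\otimes\F$.

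Thus $f(x/T)\phi_T=f(x/T)\varphi_T+o(1)$ lies within $C\eps^{1/16}$ of $\cR_H\otimes\F$. By (\ref{red}), $\varrho(T)\le C\eps^{1/16}$. Together with (\ref{good}) this gives $\limsup\varrho(t)\le C\eps^{1/16}$.
\end{proof}

\subsection{An exact formula for the ionisation probability}
\begin{corollary}\label{prob}
Under the assumptions of Theorem \ref{main}, let $\psi\in\Ran\one(H<\lambda)$ be a unit vector. Let $\Xi_n(p;k_1,\dots,k_n)$ be the $n$-photon component of $\Xi=\Omega_+^*\psi$. Then
\[Q(\psi):=\lim_{c\searrow0}\lim_{t\to\infty}\|\one(|x|\ge ct)e^{-itH}\psi\|^2=\sum_{n=0}^\infty\int|\Xi_n(p;k_1,\dots,k_n)|^2\,dp\,dk_1\cdots dk_n .\]
For every bounded continuous $F$,
\[\lim_{t\to\infty}\lkl\psi_t,F(x/t)\psi_t\rkl=(1-Q(\psi))F(0)+\int_\cB F(v(p))\,\|\Xi(p)\|_\F^2\,dp .\]
\end{corollary}
\begin{proof}
Both terms of $\psi=\Omega_+\Xi+(1-\Pi_H)\psi$ have energy below $\lambda$. Apply (\ref{asv}) to the first and (\ref{slow}) to the second. The limiting distribution of $x/t$ is absolutely continuous away from $0$, so sharp cutoffs are allowed.
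\end{proof}

\begin{remark}
Let $\psi$ be an incoming state of the kind used in \cite{Z,GZ}: the ground state of $H$, with energy $E_{\rm gs}$, plus photons of frequencies at most $\nu_1,\dots,\nu_N$. Assume $E_{\rm gs}+\sum\nu_j<\lambda$. Then the functions $\Xi_n$ are the photoionisation amplitudes at fixed $\alpha$, with no infrared regularisation. Let $\Delta E=E(0)-E_{\rm gs}$. By the intertwining relation, $\Xi$ lies in the spectral subspace where
\[\big(E(p)-E(0)\big)+H_{\rm rad}(v(p))\le\nu_1+\dots+\nu_N-\Delta E .\]
This is Einstein's bound, with the radiated energy included. For $w\ne0$ the operator $H_{\rm rad}(w)\ge0$ has no kernel, because $d_w\notin\fh$. So with probability one a photoelectron loses some of its energy to radiation.
\end{remark}

\appendix
\section{Maximal velocity and functions of the velocity}
Bounds like Lemma \ref{speed} are well known, see for example \cite{HSS,FGS1}. We include a proof of the version used here.

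\begin{proof}[Proof of Lemma \ref{speed}]
Let $Y=\theta\cdot x$ and $B(z)=e^{izY}Be^{-izY}$. Then $L(z)=L-z\theta\cdot\vv+z^2/2$. Fix a real $f\in C_0^\infty(\R)$ with $f(y)=y$ on $[-1,6]$, and put $\tilde L=\lambda f(L/\lambda)$. Then $e^{-itL}\chi(L)=e^{-it\tilde L}\chi(L)$. By (\ref{dia}), $\|\vv(L-\lambda\nu)^{-1}\|\le C\lambda^{-1/2}|\im\nu|^{-1}$ for $\nu$ in a compact set. The Helffer--Sj\"ostrand formula now shows that $B(z)$ is smooth with bounded derivatives, for $B=\tilde L$ and for $B=\chi(L)$. It also gives $\|\partial_z\tilde L(z)\|\le C\sqrt\lambda$.

Let $\varphi$ be a real function with $\int\varphi=1$, whose Fourier transform is in $C_0^\infty$ and constant near $0$. Put $B_\ell=\int\ell\varphi(\ell z)B(z)\,dz$. The higher moments of $\varphi$ vanish, so $B-B_\ell=\cO(\ell^{-\infty})$. The function $B_\ell(z)$ is entire. For $|\im z|\le1/\ell$ it satisfies $\|B_\ell(z)\|\le C\|B\|$ and $\|\partial_zB_\ell(z)\|\le C\|\partial_zB(0)\|$. Hence $\|\tilde L_\ell(\pm i/\ell)-\tilde L_\ell\|\le C\sqrt\lambda/\ell$, and
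\[\|e^{\pm Y/\ell}e^{-it\tilde L_\ell}\chi(L)_\ell\,e^{\mp Y/\ell}\|\le Ce^{C\sqrt\lambda|t|/\ell}.\]
Choose $\lambda$ so that $C\sqrt\lambda\le c_0/2$. Then the norm in the lemma is at most $Ce^{-R/2\ell}+\lkl t\rkl\,\cO(\ell^{-\infty})$. Take $\ell=\sqrt R$. The radial version follows by using the six coordinate directions.
\end{proof}

\begin{lemma}\label{semi}
Let $B(w)$, $w\in\R^3$, be operators from a Hilbert space $\cG$ to another, with $\|B(w)\|\le1$ and $\|B(w)-B(w')\|\le M|w-w'|^{1/5}$, where $M\ge1$. Let $t\ge1$, and let $\phi\in L^2(\R^3;\cG)$ satisfy $\|\phi\|\le C$ and $\|(x/t-v(p))\phi\|\le Ct^{-1/6}$. Then
\[\|(B(x/t)-B(v(p)))\phi\|\le CMt^{-1/200}.\]
Moreover there is a smooth $\tilde B$ with $\|\tilde B\|\le1$, $\|\nabla\tilde B\|\le Ct^{1/40}$, and $\|\tilde B-B\|\le CMt^{-1/200}$ on $\cV$.
\end{lemma}
\begin{proof}
Suppose first that $B$ is supported in the unit ball. Let $\tilde B$ be its mollification on the scale $\ell=t^{-1/40}$. Then $\|\tilde B-B\|\le CM\ell^{1/5}$. The norm of the Fourier transform of $\tilde B$ has $n$-th moment $\cO(\ell^{-3-n})$. Since $v$ is Lipschitz, Duhamel's formula gives
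\[\|(e^{iz\cdot x/t}-e^{iz\cdot v(p)})\phi\|\le|z|\,\|(x/t-v(p))\phi\|+Cz^2/t .\]
So $\|(\tilde B(x/t)-\tilde B(v(p)))\phi\|\le C\ell^{-4}t^{-1/6}+C\ell^{-5}t^{-1}$, which proves the claim in this case.

In general take $F\in C_0^\infty(\{|w|<1\};[0,1])$ with $F=1$ on $\cV$, so that $F(v(p))=1$. Apply the first case to $FB$ and to $F$.
\end{proof}

\end{document}
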